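# Salvetti complexes, Dilogarithms and Non-formality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every oriented matroid has a Salvetti complex, whose cohomology ring is the Orlik–Solomon algebra. For a realizable oriented matroid this complex models the complement of a complex hyperplane arrangement, so it is formal by a theorem of Brieskorn.

In this paper, we show that formality fails for general oriented matroids. We compare the logarithmic forms on the configuration spaces to which a Salvetti complex maps, and prove that formality forces a combinatorial solution of the five-term equation of the dilogarithm. This gives a non-formal Salvetti complex of rank three on 22 elements, and aspherical examples in every rank at least three. We also find two orientations of one real-representable matroid whose Salvetti complexes have different rational homotopy types.

## 0. Introduction

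### 0.1. Motivation: from graphs to oriented matroids

The cohomology of the complement of a complex hyperplane arrangement is represented by an algebra of logarithmic forms [Bri73]. The complement is therefore formal, and its rational homotopy type depends only on the matroid.

For a complexified real arrangement, Salvetti [Sal87] gave a finite model of the complement. His construction makes sense for any oriented matroid $\mathcal M$, and much of the theory survives in this generality. The complex $\mathrm{Sal}(\mathcal M)$ has the Orlik–Solomon algebra as its cohomology ring [GR90, BZ92]. It has a minimal cell model [Del08], and it is aspherical when $\mathcal M$ is supersolvable [Müc24]. This leaves the following question, which to our knowledge has been open.

**Question.** *Is the Salvetti complex of every oriented matroid formal? Is its rational homotopy type at least determined by the underlying matroid?*

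We answer both parts in the negative. A related formality problem appears in the work of Khoroshkin and Lyskov [KL25] on *graphical configuration spaces* $\mathrm{Conf}_\Gamma(\mathbb C)$, in which only points joined by an edge of $\Gamma$ must be distinct. They use logarithmic forms to prove formality for the whole system of these spaces at once, compatibly with the maps between them. We work with the small restrictions of an oriented matroid. These are still modelled on configuration spaces and carry logarithmic forms, even if the oriented matroid has no coordinates. We show that formality of the whole complex imposes a compatibility between these pieces, and that the compatibility can fail.

The closest earlier result that we know is due to Delucchi and Falk [DF17]. They proved that the group of the non-Pappus oriented matroid is not an arrangement group. Real arrangements with the same matroid can have different fundamental groups [AGV20], but their complements are formal. Non-formality is known in several neighbouring settings: in positive characteristic [Mat06], for planes in $\mathbb R^4$ [DPS09], and for Milnor fibres (see [Suc26]). Sugawara [Sug26] recently studied cohomology and minimality for topological line arrangements.

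Two ideas are borrowed. Gluing arrangements along a pencil of lines, in order to create a conflict in the lower central series, goes back to Rybnikov [Ryb11]. The use of the Rogers dilogarithm as a cochain on real configurations comes from combinatorial formulas for the first Pontryagin class [GGL75, GM82].

### 0.2. Outline of the main results

**Theorem A** (Theorem 4.2, Corollary 4.3). *There is an oriented matroid of rank $3$ on $22$ elements whose Salvetti complex is not formal over any field of characteristic zero. In fact, its fundamental group is not $1$-formal. In every rank $r\ge3$ there is a supersolvable oriented matroid whose group is not $1$-formal.*

Oriented matroids of rank at most two are realizable, so the bound on the rank is sharp. Representability of the underlying matroid does not restore formality either.

**Theorem B** (Theorem 4.4). *There is a matroid of rank $3$ with two orientations $\mathcal M_0$ and $\mathcal M_1$ such that $\mathcal M_0$ is realizable and $\pi_1\mathrm{Sal}(\mathcal M_1)$ is not $1$-formal. The two Salvetti complexes have isomorphic integral cohomology rings, but their fundamental groups have non-isomorphic Malcev completions.*

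Both statements follow from a necessary condition for formality, which is a finite system of linear equations. A *pencil* is a flat of rank two. Its elements carry a *dihedral order*, that is, a cyclic order up to reversal. A *perspectivity* consists of distinct elements $o,\ell,e_1,e_2,e_3,f_1,f_2,f_3$ such that:

- $o,e_1,e_2,e_3$ lie in a pencil $P$, and $o,f_1,f_2,f_3$ lie in another pencil $P'$;
- $\ell\notin P\cup P'$, and each triple $\{\ell,e_i,f_i\}$ has rank two.

**Theorem C** (Theorem 3.4). *Suppose that $\pi_1\mathrm{Sal}(\mathcal M)$ is $1$-formal. Then there is an alternating real function $\theta$ on quadruples of distinct elements of a common pencil such that:*

1. *$\theta(o,e_1,e_2,e_3)=\theta(o,f_1,f_2,f_3)$ for every perspectivity;*
2. *$\sum_{i=0}^4(-1)^i\,\theta(e_0,\dots,\widehat{e_i},\dots,e_4)=1$ for any five elements of a pencil listed in their dihedral order.*

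We call such a function a *dilogarithm* on $\mathcal M$. For a realizable oriented matroid, one is given by the suitably normalized Rogers dilogarithm of the cross-ratio.

### 0.3. Structure of the paper

In §1 we recall the Salvetti complex and extract from formality a family of elements of its Malcev Lie algebra. In §2 we study their images under the monodromy of logarithmic forms. In §3 we construct the dilogarithm from these images. The examples are built in §4, which uses only the statement of Theorem C.

## 1. Salvetti complexes

In this section, we fix notation and collect the facts that we need. We refer to [BLSWZ99] for oriented matroids. All of them are assumed to be simple.

### 1.1. The poset model

Let $\mathcal M$ be an oriented matroid on a set $E$. The *Salvetti poset* consists of the pairs $(F,T)$, where $T$ is a tope and $F\le T$ is a covector. The order is
$$(F,T)\le(F',T')\iff F'\le F\ \text{ and }\ F\circ T'=T .$$
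Its geometric realization is $\mathrm{Sal}(\mathcal M)$. By [McC66], it is naturally weakly equivalent to the poset itself, with lower sets as open sets.

Restricting sign vectors to $S\subset E$ gives a map $\mathrm{Sal}(\mathcal M)\to\mathrm{Sal}(\mathcal M|S)$. These maps commute with the involution
$$\iota(F,T)=(F,F\circ(-T)),$$
which fixes the points $(T,T)$.

Suppose that real linear forms $\alpha=(\alpha_e)$ realize $\mathcal M$. The complement of the complexified arrangement maps continuously to the poset by
$$x+iy\longmapsto\bigl(\operatorname{sgn}\alpha(x),\ \operatorname{sgn}\alpha(x)\circ\operatorname{sgn}\alpha(y)\bigr).$$
This *sign map* is a weak equivalence [Sal87, BZ92]; compare [KL25, §5] for graphs. It commutes with restrictions and takes complex conjugation to $\iota$.

For any $\mathcal M$, the ring $H^\bullet(\mathrm{Sal}(\mathcal M);\mathbb Z)$ is the Orlik–Solomon algebra of the underlying matroid [GR90, BZ92]. Its generator $\omega_e$ is pulled back from the circle $\mathrm{Sal}(\mathcal M|e)$. In a realization, $\omega_e$ is the class of $\frac1{2\pi i}d\log\alpha_e$. In particular $\iota^*\omega_e=-\omega_e$.

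**Remark 1.1.** The involution acts on $H^k$ by $(-1)^k$. Hence an equivariantly transferred $A_\infty$-structure on rational cohomology has $m_n=0$ for odd $n$. Rational triple Massey products therefore never detect non-formality of a Salvetti complex.

### 1.2. Holonomy Lie algebra and 1-formality

Fix a tope $T$. Let $G$ be the fundamental group of $\mathrm{Sal}(\mathcal M)$ at $(T,T)$, and let $\mathfrak m$ be its real Malcev Lie algebra. Let $(h_e)$ be the basis of $H_1$ dual to $(\omega_e)$. The holonomy Lie algebra $\mathfrak h$ of the Orlik–Solomon algebra is generated by the $h_e$, with relations [Koh83]
$$\Bigl[h_e,\sum_{f\in Q}h_f\Bigr]=0\qquad\text{for each pencil $Q$ and each } e\in Q .$$

The group $G$ is $1$-formal if and only if there is a filtered isomorphism $\widehat{\mathfrak h}\to\mathfrak m$ inducing the identity on $H_1$. This holds whenever $\mathrm{Sal}(\mathcal M)$ is formal over a field of characteristic zero; see [Sul77, PS09].

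**Lemma 1.2.** *If $G$ is $1$-formal, there are elements $\xi_e\in\mathfrak m$ lifting the $h_e$ such that $\iota\xi_e=-\xi_e$ and*
$$\Bigl[\xi_e,\sum_{f\in Q}\xi_f\Bigr]=0\qquad\text{for each pencil $Q$ and each } e\in Q.\tag{1}$$

*Proof.* Identify $\mathfrak m$ with $\widehat{\mathfrak h}$, and let $\varepsilon$ act by $(-1)^k$ in degree $k$. The automorphism $g=\iota\varepsilon$ is pro-unipotent and satisfies $\varepsilon g\varepsilon=g^{-1}$. Hence $\iota=g^{1/2}\varepsilon g^{-1/2}$. Put $\xi_e=g^{1/2}(h_e)$. ∎

## 2. Logarithmic forms and configuration spaces

In this section and the next, we assume that $G$ is $1$-formal and fix elements $\xi_e$ as in Lemma 1.2. The monodromy of a flat form $\Omega$ means that of the equation $dY=\Omega Y$, and loops are multiplied from right to left. A superscript $(k)$ denotes the component of degree $k$.

### 2.1. Charts of a pencil

Let $S$ be a subset of a pencil $P$ with $|S|\ge3$. Let $\mathfrak f_S$ be the complex Lie algebra generated by $x_e$, $e\in S$, with the single relation $\sum_e x_e=0$. It is free of rank $|S|-1$.

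**Definition 2.1.** A *chart* of $S$ is a realization of $\mathcal M|S$ by linear forms $\alpha_e$ on $\mathbb R^2$, together with a base point in the chamber $T|S$.

A chart gives a flat form $\frac1{2\pi i}\sum_{e\in S}x_e\,d\log\alpha_e$. Composing its monodromy with $G\to\pi_1\mathrm{Sal}(\mathcal M|S)$, we obtain a homomorphism of Lie algebras
$$\rho\colon\mathfrak m\to\widehat{\mathfrak f}_S .$$
Put $\eta_e=\rho(\xi_e)$ for $e\in E$. Then $\eta_e^{(1)}=x_e$ for $e\in S$, and $\eta_e^{(1)}=0$ otherwise.

Linear changes of coordinates and positive rescalings of the $\alpha_e$ do not affect $\rho$. We may therefore *normalize* a chart so that the base point is $(0,1)$ and $\alpha_e=T_e\cdot(z_1-a_ez_0)$. In the coordinate $z=z_1/z_0$, the form becomes
$$\frac1{2\pi i}\sum_{e\in S}x_e\,d\log(z-a_e),$$
and the base point becomes the regular point $z=\infty$.

The linear order of the real numbers $a_e$ is determined by $\mathcal M|S$ and $T$ up to reversal. Using $z_0\mapsto-z_0$, we fix one of the two orders. Normalized charts then form a convex open set, consisting of all tuples $(a_e)$ in this order.

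**Lemma 2.2.** *We have $\eta_e=0$ for all $e\notin P$.*

*Proof.* Otherwise, let $k\ge2$ be the least degree occurring in one of these elements, say in $\eta_e$. For $f\in S$, the pencil spanned by $e$ and $f$ meets $P$ only in $f$. Since $2k>k+1$, the part of (1) of degree $k+1$ gives $[\eta_e^{(k)},x_f]=0$. But $\mathfrak f_S$ has trivial centre. ∎

### 2.2. Moving the points

For distinct $e,f\in S$, define a derivation $t_{ef}=t_{fe}$ of $\mathfrak f_S$ by
$$t_{ef}x_e=[x_e,x_f],\qquad t_{ef}x_f=[x_f,x_e],\qquad t_{ef}x_g=0\quad(g\ne e,f).$$
In $\mathfrak f_S\rtimes\operatorname{Der}\mathfrak f_S$, the elements $x_e$ and $t_{ef}$ satisfy the Drinfeld–Kohno relations of the complete graph on $S\sqcup\{z\}$. For a normalized chart, put
$$D=\frac1{2\pi i}\sum_{\{e,f\}\subset S}\log|a_e-a_f|\;t_{ef}.\tag{2}$$

**Lemma 2.3.** *For $e\in S$, the following hold.*

1. *The component $\eta_e^{(k)}$ is real for odd $k$ and imaginary for even $k$.*
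2. *As a function of the normalized chart, $\eta_e$ satisfies $d\eta_e=(dD)\eta_e$.*
3. *$\eta_e^{(2)}=Dx_e$.*

*Proof.* For the first claim, conjugating both the variable and the coefficients changes the sign of the form. Thus $\overline{\rho(\iota\xi)}=\varepsilon\rho(\xi)$ for $\xi\in\mathfrak m$, where $\varepsilon$ again acts by $(-1)^k$. Now use $\iota\xi_e=-\xi_e$.

For the second claim, note that the sign map is jointly continuous in the chart and the point. So the loops representing a given $\gamma\in G$ can be chosen to vary continuously with $(a_e)$. By the Drinfeld–Kohno relations, the Knizhnik–Zamolodchikov form
$$\frac1{2\pi i}\sum_e x_e\,d\log(z-a_e)+dD$$
is flat in all the variables $z$ and $a_e$. Since $\sum x_e=0$, it is regular along $z=\infty$ and restricts there to $dD$. Hence $d\rho(\gamma)=(dD)\rho(\gamma)$. As $dD$ is a derivation, the same equation holds on $\mathfrak m$.

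For the third claim, let $m$ be a standard loop around $a_e$. Its monodromy is $g^{-1}e^{x_e}g$, where $g$ is the regularized transport from $\infty$ to $a_e$. Modulo $x_e$, and for some branches of the logarithm,
$$g^{(1)}=\frac1{2\pi i}\sum_{f\ne e}\log(a_e-a_f)\,x_f .$$
The logarithm of the monodromy therefore has quadratic part $[x_e,g^{(1)}]$, which is $Dx_e$ plus a real element. In the real Malcev Lie algebra of the punctured sphere, the image of $\xi_e$ differs from $\log m$ by brackets. Hence $\eta_e^{(2)}-Dx_e$ is real. By the first claim it is also imaginary, so it vanishes. ∎

### 2.3. Perspectivities and deletion of an edge

Consider a perspectivity, and put $S=\{o,e_1,e_2,e_3\}$ and $S'=\{o,f_1,f_2,f_3\}$. Every oriented matroid of rank three on at most eight elements is realizable [GP80]. So we may choose a realization of the restriction to $S\cup S'\cup\{\ell\}$, with a base point in the chamber given by $T$.

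Send $o$ to infinity. In suitable real affine coordinates, the other lines are
$$e_i=\{z=c_i\},\qquad f_i=\{z'=c_i\},\qquad \ell=\{z=z'\}.$$
This gives charts of $S$ and $S'$ with the same four points $\infty,c_1,c_2,c_3$. Let $\eta$ and $\eta'$ be the corresponding families. Identify both $\mathfrak f_S$ and $\mathfrak f_{S'}$ with the free Lie algebra $\mathfrak f$ on $x_1,x_2,x_3$.

Let $U$ be the complement of the seven affine lines, and put $\Sigma=\mathbb C\setminus\{c_1,c_2,c_3\}$. The inclusion $U\subset\Sigma\times\Sigma$ is a fibre of the inclusion of graphical configuration spaces
$$\mathrm{Conf}_{K_5}(\mathbb C)\subset\mathrm{Conf}_{K_5\setminus\text{edge}}(\mathbb C)$$
over $\mathrm{Conf}_{K_3}(\mathbb C)$. The generator of the deleted edge ties the two factors together.

**Proposition 2.4.** *There is a series $u\in\mathbb C\langle\!\langle x_1,x_2,x_3\rangle\!\rangle$ with constant term $1$ such that*
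$$\eta_o\,u=u\,\eta'_o,\qquad\eta_{e_i}\,u=u\,\eta'_{f_i}\quad(i=1,2,3).$$

*Proof.* Let $\mathfrak g$ be the Lie algebra generated by $X_i$, $Y_i$ and $t$, subject to two kinds of relations. First, $[X_i,Y_j]=0$ for $i\neq j$. Second, $X_i+Y_i+t$ commutes with each of $X_i$, $Y_i$ and $t$. The form
$$\frac1{2\pi i}\Bigl(\sum_jX_j\,d\log(z-c_j)+\sum_jY_j\,d\log(z'-c_j)+t\,d\log(z-z')\Bigr)$$
on $U$ is flat. Its monodromy gives a homomorphism $\mathfrak m\to\widehat{\mathfrak g}$. Let $\zeta_e$ be the image of $\xi_e$.

Let $\mathfrak n$ be the closed ideal generated by $t$. Then $\widehat{\mathfrak g}/\mathfrak n=\widehat{\mathfrak f}\times\widehat{\mathfrak f}$. The two projections $p,p'$ take the form above to the forms of the two charts. Therefore $p(\zeta_e)=\eta_e$ and $p'(\zeta_e)=\eta'_e$. By Lemma 2.2, we have $\zeta_e\in\mathfrak n$ whenever $e\notin P\cup P'$.

Let $E_{jk}$, $0\le j,k\le4$, be the matrix units. Consider the assignment
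$$X_i\mapsto x_iE_{00}+E_{0i},\qquad Y_i\mapsto x_iE_{44}-x_iE_{i4},\qquad t\mapsto E_{04}.$$
These matrices satisfy
$$[X_i,Y_j]=-\delta_{ij}\,x_iE_{04},\qquad[X_i,t]=x_iE_{04},\qquad[Y_i,t]=-x_iE_{04},$$
so they define a representation of $\mathfrak g$. It extends to $\widehat{\mathfrak g}$, because an element of degree $k$ has entries of degree at least $k-1$. For $\zeta\in\widehat{\mathfrak g}$ and any series $v$, this representation satisfies
$$[\zeta,vE_{04}]=\bigl(p(\zeta)v-v\,p'(\zeta)\bigr)E_{04}.\tag{3}$$
In particular, $\mathfrak n$ maps to matrices of the form $vE_{04}$. Since $\zeta_\ell\in\mathfrak n$ has linear part $t$, it maps to $uE_{04}$ for a series $u$ with constant term $1$.

By (1) and (3), every pencil $Q$ containing $\ell$ satisfies
$$\sum_{e\in Q}\eta_e\,u=\sum_{e\in Q}u\,\eta'_e .$$
By Lemma 2.2, only $Q\cap P$ contributes on the left and only $Q\cap P'$ on the right. Each of these sets has at most one element. Taking for $Q$ the pencils spanned by $\{\ell,e_i\}$ and by $\{\ell,o\}$ gives the result. ∎

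The matrices in this proof are an infinitesimal form of the homotopy intersection pairing of a surface; compare [MT13].

## 3. Dilogarithms and formality

In this section, we extract a number from the cubic terms of the $\eta_e$ and determine how it depends on the chart.

### 3.1. An alternating functional

Call a family $(\eta_e)_{e\in S}$ in $\widehat{\mathfrak f}_S$ *admissible* if $\eta_e^{(1)}=x_e$ and $\sum_e\eta_e^{(2)}=0$. Such a family can be written uniquely as
$$\eta_e=x_e+Dx_e+\tfrac12D^2x_e+\delta_e+(\text{terms of degree}\ge4),\tag{4}$$
where $D$ is a derivation of degree one and $\delta_e\in\mathfrak f_S^{(3)}$. By Lemma 2.3, the family of a chart is admissible, its derivation is given by (2), and its $\delta_e$ are real.

We call a linear functional on a representation of a symmetric group *alternating* if it transforms by the sign character. Take $S=\{1,2,3,4\}$ and $H=\mathfrak f_S^{(1)}$. We regard a derivation of degree two as the element of $\operatorname{Map}(S,H^{\otimes3})$ given by its values on the $x_e$.

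**Lemma 3.1.** *There is an alternating functional $\tau$ on $\operatorname{Map}(S,H^{\otimes3})$, defined over $\mathbb R$, with $\tau([t_{12},t_{23}])=1$. It vanishes on the map $e\mapsto[v,x_e]$ for every $v\in H\otimes H$.*

*Proof.* The irreducible $\Sigma_4$-modules $H$ and $H\otimes\mathrm{sgn}$ are not isomorphic. So $H\otimes H$ contains no sign representation, and the second assertion holds for every alternating functional.

We have $\sum_{f\ne e}t_{ef}=-\operatorname{ad}x_e$. Modulo inner derivations, it follows that
$$t_{12}\equiv t_{34},\qquad t_{13}\equiv t_{24},\qquad t_{14}\equiv t_{23},\qquad t_{12}+t_{13}+t_{23}\equiv0.\tag{5}$$
Hence $\kappa=[t_{12},t_{23}]$ transforms by the sign character modulo inner derivations.

The derivation $\kappa$ is not inner. Indeed, $\kappa x_4=0$, and no nonzero Lie element of degree two commutes with $x_4$, whereas $\kappa x_1=-[x_1,[x_2,x_3]]\neq0$. Thus $\kappa$ has a nonzero component of sign type, and $\tau$ exists. ∎

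For an admissible family indexed by an ordered quadruple, put $\vartheta(\eta)=\tau(\delta)$. Reordering the quadruple multiplies $\vartheta$ by the sign of the permutation.

**Lemma 3.2.** *If two admissible families are conjugate by a series $u$ with constant term $1$, they have the same value of $\vartheta$.*

*Proof.* Write $u=e^w(1+v+\cdots)$ with $w\in H$ and $v\in H\otimes H$. Conjugation by the second factor keeps $D$ and adds $[v,x_e]$ to $\delta_e$. By the Baker–Campbell–Hausdorff formula, conjugation by $e^w$ replaces $D$ by $D+\operatorname{ad}w$ and adds
$$\tfrac12[\operatorname{ad}w,D]x_e=-\tfrac12[Dw,x_e]$$
to $\delta_e$. By Lemma 3.1, neither change affects $\tau(\delta)$. ∎

**Lemma 3.3.** *Take a chart of $S=\{e_0,\dots,e_4\}$. Let $\vartheta_i$ be the value of $\vartheta$ for the induced chart of $(e_0,\dots,\widehat{e_i},\dots,e_4)$. Then $\sum_i(-1)^i\vartheta_i=0$.*

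*Proof.* The projection $x_{e_i}\mapsto0$ takes the logarithmic form of $S$ to that of $S\setminus e_i$. It also intertwines the derivations (2). So it takes $\delta_e$, for $e\neq e_i$, to the corresponding element for $S\setminus e_i$. The sum in question is therefore the value at $\delta$ of an alternating functional on the $\Sigma_5$-module $\operatorname{Map}(S,\mathfrak f_S^{(3)})$.

We claim that every such functional is zero. By Frobenius reciprocity, it is determined by an alternating functional on $\mathfrak f_S^{(3)}$ for the stabilizer $\Sigma_4$ of $e_0$. This group permutes the free generators $x_{e_1},\dots,x_{e_4}$.

A bracket involving at most two of these generators is fixed by a transposition, so the functional kills it. For a bracket $[x,[x',x'']]$ of three distinct generators, the functional takes the same value on its three cyclic permutations. Their sum is zero by the Jacobi identity, so this value is zero too. ∎

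### 3.2. The five-term equation

The Rogers dilogarithm $L\colon(0,1)\to\mathbb R$ is defined by $L(0^+)=0$ and
$$dL=-\tfrac12\bigl(\log(1-\lambda)\,d\log\lambda-\log\lambda\,d\log(1-\lambda)\bigr).$$
We use two classical identities [Zag07]:
$$L(\lambda)+L(1-\lambda)=\frac{\pi^2}6,\qquad L\Bigl(\frac{3-\sqrt5}2\Bigr)=\frac{\pi^2}{15}.$$

For four points of $\mathbb{RP}^1$ listed in dihedral order, put
$$\Lambda(a_1,a_2,a_3,a_4)=L(\lambda)-\frac{\pi^2}{12},\qquad\lambda=\frac{(a_1-a_2)(a_3-a_4)}{(a_1-a_3)(a_2-a_4)}.$$
A cyclic shift replaces $\lambda$ by $1-\lambda$, and reversal preserves $\lambda$. By the first identity, $\Lambda$ extends to an alternating, projectively invariant function of all quadruples of distinct points.

**Theorem 3.4.** *If $G$ is $1$-formal, then $\mathcal M$ admits a dilogarithm.*

*Proof.* For an ordered quadruple in a pencil, choose a chart and put
$$\theta=\frac{12}{\pi^2}\bigl(4\pi^2\vartheta-\Lambda\bigr).$$
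This is real and alternating.

We first show that $\theta$ does not depend on the chart. Label the quadruple so that normalized charts satisfy $a_1<a_2<a_3<a_4$. Lemma 2.3 gives $d\eta_e^{(3)}=(dD)Dx_e$. Together with (4), this yields
$$d\delta_e=\tfrac12[dD,D]\,x_e .$$
By (2) and (5), modulo inner derivations,
$$D\equiv\frac1{2\pi i}\bigl(\log\lambda\;t_{12}+\log(1-\lambda)\;t_{23}\bigr).$$
Applying $\tau$, we find
$$d\vartheta=\frac1{2(2\pi i)^2}\bigl(\log(1-\lambda)\,d\log\lambda-\log\lambda\,d\log(1-\lambda)\bigr)=\frac{dL}{4\pi^2}.$$
So $\theta$ is constant on the connected set of normalized charts.

For a perspectivity, use the two charts of §2.3. They have the same $\Lambda$. By Proposition 2.4 and Lemma 3.2, they have the same $\vartheta$. This proves the first condition of Theorem C.

For five elements of a pencil, choose a chart whose points form a regular pentagon in $\mathbb{RP}^1$. By Lemma 3.3, the alternating sum of the five values of $\vartheta$ is zero. For any alternating function $\varphi$,
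$$\sum_{i=0}^4(-1)^i\varphi(e_0,\dots,\widehat{e_i},\dots,e_4)=\sum_{i\in\mathbb Z/5}\varphi(e_{i+1},e_{i+2},e_{i+3},e_{i+4}).\tag{6}$$
Each quadruple on the right has $\lambda=(3-\sqrt5)/2$. The alternating sum of the values of $\Lambda$ is therefore $5(\pi^2/15-\pi^2/12)=-\pi^2/12$. This proves the second condition. ∎

## 4. Non-formal oriented matroids

In this section, we construct oriented matroids that admit no dilogarithm. We describe them by pseudoline arrangements. Such an arrangement defines an oriented matroid of rank three up to reorientation, and its dependent triples are the concurrent ones [BLSWZ99, Ch. 6].

### 4.1. Gluing along a pencil

Fix a point $p\in\mathbb{RP}^2$.

**Lemma 4.1.** *Let $P$ be a finite set with a dihedral order. Let $\mathcal A_1,\dots,\mathcal A_m$ be real line arrangements of rank three. Suppose that the set $P_j$ of all lines of $\mathcal A_j$ through $p$ is identified with a subset of $P$, preserving dihedral orders. Then there is an oriented matroid of rank three on*
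$$P\sqcup\bigsqcup_j(\mathcal A_j\setminus P_j)$$
*in which $P$ is a pencil with the given order. Its dependent triples are exactly the triples in $P$ and the concurrent triples of the individual $\mathcal A_j$.*

*Proof.* Use coordinates $[\cos s:\sin s:y]$ on $\mathbb{RP}^2\setminus\{p\}$. Lines through $p$ are the verticals $s=\text{const}$. The other lines are the graphs of the functions $g(s)=\alpha\cos s+\beta\sin s$. Choose verticals $s=s_e$, $e\in P$, in the given order.

After reflecting $\mathcal A_j$ if necessary, choose a diffeomorphism $\phi_j$ of $\mathbb R$ that commutes with translation by $\pi$ and has two properties:

- for $e\in P_j$, it sends $s_e$ to the position of $e$ in $\mathcal A_j$;
- for $e\notin P_j$, it sends $s_e$ to a vertical containing no vertex of $\mathcal A_j$ other than $p$.

Next choose generic lines $y=k_j(s)$. Replace each line $y=g(s)$ of $\mathcal A_j$ by the curve
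$$y=k_j(s)+\epsilon\,g(\phi_j(s)).$$
For fixed $j$, these curves and the verticals of $P_j$ form a homeomorphic copy of $\mathcal A_j$.

For $i\ne j$, the function $k_i-k_j$ has exactly one zero modulo $\pi$, and it is simple. For small $\epsilon>0$, a curve of the $i$-th family therefore crosses a curve of the $j$-th family exactly once, near that zero. By genericity, these zeros differ from each other, from the $s_e$, and from the $s$-coordinates of the vertices within each family. So all these crossings are double points, and we obtain the required pseudoline arrangement. ∎

If all the $\phi_j$ can be taken to be the identity, the curves are straight and the resulting oriented matroid is realizable.

### 4.2. The pentagon and the square

Let $C\subset\mathbb R$ be a finite set with $C=-C$. Let $\mathcal R(C)$ consist of the line at infinity $o$, the lines $x=c$ and $y=c$ for $c\in C$, and the two lines $y=\pm x$. Write $e_c$ for the line $x=c$, and take for $p$ the common point of $o$ and the $e_c$. There are $|C|+2$ lines that miss $p$.

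Each of the lines $y=\pm x$ gives perspectivities between the vertical and horizontal pencils. So a dilogarithm on any oriented matroid containing $\mathcal R(C)$ satisfies
$$\theta(o,e_c,e_{c'},e_{c''})=\theta(o,e_{-c},e_{-c'},e_{-c''}).\tag{7}$$

**Theorem 4.2.** *There is an oriented matroid of rank three on $22$ elements that admits no dilogarithm. Its group is not $1$-formal, and its Salvetti complex is not formal.*

*Proof.* Apply Lemma 4.1 to $P=\mathbb Z/5$ and the following three arrangements:

- a copy of $\mathcal R(\{\pm1,\pm2\})$ attached along $P$ with $o=0$;
- a second copy attached along $P$ with $o=1$;
- a copy of $\mathcal R(\{0,\pm1\})$ attached along $\{1,2,3,4\}$.

The result has $5+6+6+5=22$ elements. Suppose that $\theta$ is a dilogarithm on it, and put $\theta_i=\theta(i+1,i+2,i+3,i+4)$. By (6), we have $\sum_i\theta_i=1$.

Reversing a quadruple is an even permutation. For the first copy, (7) expresses invariance under the reflection $i\mapsto-i$, and gives $\theta_1=\theta_4$ and $\theta_2=\theta_3$. For the second copy, the reflection is $i\mapsto2-i$, and we get $\theta_0=\theta_2$ and $\theta_3=\theta_4$. Hence every $\theta_i$ equals $1/5$.

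For the third arrangement, the reflection in (7) is a transposition of $\{1,2,3,4\}$. This gives $\theta_0=0$, a contradiction. The remaining assertions follow from Theorem 3.4 and §1.2. ∎

**Corollary 4.3.** *In every rank $r\ge3$ there is a supersolvable oriented matroid whose group is not $1$-formal. Its Salvetti complex is aspherical and not formal.*

*Proof.* Add to the arrangement above a vertical through every vertex that does not already lie on one. The pencil at $p$ becomes modular, so the oriented matroid is supersolvable. Adding coloops raises the rank and preserves supersolvability. A dilogarithm on the result would restrict to one on the original $22$ elements, so none exists. Finally, supersolvable oriented matroids have aspherical Salvetti complexes [Müc24]. ∎

### 4.3. Two orientations of one matroid

We need an arrangement that forces two disjoint quadruples of a pencil to have the same value of $\theta$.

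Let $q_1,\dots,q_4,q'_1,\dots,q'_4$ be distinct lines through $p$, such that the two quadruples have the same cross-ratio. Choose points $p_1\in q_1$ and $p_2\in q'_3$ different from $p$, and let $b_2$ be the line $p_1p_2$. Choose further lines $b_3,b_4$ through $p_1$ and $c_1,c_4$ through $p_2$ so that all four quadruples
$$(q_1,q_2,q_3,q_4),\quad(q_1,b_2,b_3,b_4),\quad(c_1,b_2,q'_3,c_4),\quad(q'_1,q'_2,q'_3,q'_4)$$
have that cross-ratio.

Neighbouring quadruples have different centres and share a line in the same position. Their other three pairs of corresponding lines therefore meet on an axis, which contains neither centre. We call the arrangement formed by the four quadruples and the three axes a *bridge*. Its three perspectivities force
$$\theta(q_1,q_2,q_3,q_4)=\theta(q'_1,q'_2,q'_3,q'_4).$$
None of the added lines passes through $p$. For the middle axis, this holds because it differs from $q_1$ and contains the point $q_1\cap c_1\ne p$.

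All lines of a bridge are rational functions over $\mathbb Q$ of eleven free parameters, which specify $q_1,\dots,q_4$, $q'_1,q'_2,q'_3$, $p_1$, $p_2$, $b_3$ and $c_1$. Call the bridge *generic* if these parameters are algebraically independent. All generic bridges have the same labelled matroid.

**Theorem 4.4.** *There are oriented matroids $\mathcal M_0$ and $\mathcal M_1$ of rank three, with the same underlying matroid, such that $\mathcal M_0$ is realizable and $\mathcal M_1$ admits no dilogarithm.*

*Proof.* Let $O$ be the set of the twelve dihedral orders on $I=\{0,\dots,4\}$, and put $P=O\times I$. We use one generic bridge for each $i\in I$ and each pair $\sigma\neq\sigma'$ in $O$ inducing the same dihedral order on $I\setminus i$. It joins the quadruples
$$\bigl((\sigma,j)\bigr)_{j\ne i}\qquad\text{and}\qquad\bigl((\sigma',j)\bigr)_{j\ne i}.$$
We apply Lemma 4.1 to these data for two different orders on $P$. By that lemma, the underlying matroid is the same in both cases.

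*The realizable orientation.* Choose $a_0,\dots,a_4\in\mathbb R$ and elements $g_\sigma\in\mathrm{PGL}_2(\mathbb R)$ for $\sigma\in O$. Place $(\sigma,j)$ at the position $g_\sigma(a_j)$ in the pencil through $p$. The required cross-ratios agree. Take all these parameters, together with the remaining parameters of the bridges, to be algebraically independent.

Each bridge is then generic. The position of any line of $P$ outside a given bridge is transcendental over the field of definition of that bridge. Such a line therefore avoids all vertices of the bridge other than $p$. So we can take every $\phi_j$ to be the identity, and we obtain a realizable oriented matroid $\mathcal M_0$.

*The second orientation.* Place the blocks $\{\sigma\}\times I$ in disjoint arcs, and order the block of $\sigma$ according to $\sigma$. Two quadruples that are to be joined then have the same dihedral order. A real projective transformation carries the first quadruple into the arc of the second, in the required linear order. After a small perturbation, this gives a generic bridge with the prescribed order on its eight lines through $p$. Lemma 4.1 produces $\mathcal M_1$.

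Suppose that $\theta$ is a dilogarithm on $\mathcal M_1$. Let $\theta_{\sigma,i}$ be its value on $((\sigma,j))_{j\ne i}$, with $j$ increasing. All symmetries of a pentagon are even permutations, so each $\sigma\in O$ has a well-defined sign. The left side of the five-term equation is alternating in its five arguments. Hence
$$\sum_{i}(-1)^i\,\theta_{\sigma,i}=\operatorname{sgn}\sigma .$$
Multiplying by $\operatorname{sgn}\sigma$ and summing over $O$ gives
$$\sum_i(-1)^i\sum_{\sigma\in O}\operatorname{sgn}(\sigma)\,\theta_{\sigma,i}=12 .$$

Because of the bridges, $\theta_{\sigma,i}$ depends only on $i$ and on the order that $\sigma$ induces on $I\setminus i$. Each such order has four extensions to $I$, obtained by inserting $i$ into one of four gaps. Their signs alternate. So every inner sum is zero, a contradiction. ∎

The complex $\mathrm{Sal}(\mathcal M_0)$ is formal by Brieskorn's theorem, while $\pi_1\mathrm{Sal}(\mathcal M_1)$ is not $1$-formal by Theorem 3.4. Since $1$-formality depends only on the Malcev completion, Theorem B follows.
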